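\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{A note on distances in convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ and $Y$ be independent uniform points of a convex body
$K\subset\R^n$. We prove that $\P(X-Y\in t(K-K))\geq(t(2-t))^n$ for
$0<t<1$, with equality only for parallelotopes. When $K=-K$ we obtain
the sharp bound for every linear combination of $X$ and $Y$, and in
particular $\P(X+Y\in K)\geq(3/4)^n$. This is the first nontrivial case
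of a sequence of inequalities whose limit is the strong slicing conjecture
for symmetric bodies. That conjecture itself is not proved here.
\end{abstract}

\section{Introduction}

The strong slicing conjecture for symmetric bodies asks whether the cube
has the largest isotropic constant
\[
L_K=\frac{\det(\cov(K))^{1/(2n)}}{|K|^{1/n}}
\]
among all convex bodies $K\subset\R^n$ with $K=-K$. Throughout, convex
bodies are compact and have interior points, $|K|$ stands for volume, and
$\cov(K)$ is the covariance matrix of a uniform point of $K$. We write
$\|\cdot\|_K$ for the norm whose unit ball is a symmetric body $K$.
See~\cite{BGVV} for background.

Klartag and Lehec~\cite{KL}, using an estimate of Guan~\cite{Guan}, showed
that $L_K$ is bounded by an absolute constant. A preprint of
OpenAI~\cite{OpenAI}, which we do not use, asserts that simplices are the
maximizers among all convex bodies. The symmetric conjecture is known in the
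plane~\cite{BB} and, to our knowledge, is open in general.

The conjecture is the limit of a sequence of extremal problems about
finite sums. Let $X_1,X_2,\ldots$ be independent and uniform in a symmetric
body $K$, and put
\[
p_k(K)=\P(X_1+\cdots+X_{k-1}\in K),\qquad k\geq2.
\]
This affine invariant is $|K|$ times the density of $X_1+\cdots+X_k$ at
the origin. By the local central limit theorem,
\[
\lim_{k\to\infty}(2\pi k)^{n/2}\,p_k(K)=L_K^{-n}.
\]
So the conjecture would follow if the cube minimized $p_k$ for infinitely
many $k$. Since $p_2\equiv1$, the first case to consider is $k=3$. It asks
in which normed space two random points of the unit ball are least likely
to be within distance one of each other.

The opposite extremal problem is well understood. Ellipsoids maximize
every $p_k$, by the rearrangement inequality of Brascamp, Lieb and
Luttinger~\cite{BLL}. Arias-de-Reyna, Ball and Villa~\cite{ABV} deduced
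from the sharp Young inequality that, for $X,Y$ independent and uniform
in $K=-K$,
\[
\P(\|X-Y\|_K\leq t)\leq\left(\frac{t^2(4-t^2)}4\right)^{n/2},
\qquad 0<t<\sqrt2 .
\]
For related estimates with more summands see~\cite{BMMP,GM}. From below,
the inclusion $K\cap(x+K)\supset x/2+(1-\|x\|_K/2)K$, which underlies the
Rogers--Shephard inequality~\cite{RS}, gives $p_3(K)\geq2^{-n}$, whereas
the cube has $p_3=(3/4)^n$. We are not aware of an earlier lower bound with
a better exponential rate.

We solve the minimization problem for $k=3$ in every dimension, and in
fact compare the entire distribution of the distance. No symmetry is needed
if distances are measured in the norm of the difference body.

\begin{theorem}[Distances]\label{thm:distance}
Let $X,Y$ be independent and uniform in a convex body $K\subset\R^n$.
For every $0<t<1$,
\[
\P\bigl(X-Y\in t(K-K)\bigr)\geq\bigl(t(2-t)\bigr)^n,
\]
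with equality if and only if $K$ is a parallelotope.
\end{theorem}

Integrating in $t$ gives the sharp bound for the mean distance,
\[
\E\|X-Y\|_{K-K}\leq1-\frac{4^n(n!)^2}{(2n+1)!}.
\]
For symmetric $K$ the choice $t=1/2$ gives $p_3(K)\geq(3/4)^n$.
Under symmetry we can also allow arbitrary coefficients.

\begin{theorem}[Weighted sums]\label{thm:weights}
Let $X,Y$ be independent and uniform in a convex body $K=-K\subset\R^n$,
and let $U,V$ be independent and uniform in $[-1,1]$.
For all $\alpha,\beta,t>0$,
\[
\P\bigl(\|\alpha X+\beta Y\|_K\leq t\bigr)
\geq\P\bigl(|\alpha U+\beta V|\leq t\bigr)^n .
\]
When $|\alpha-\beta|<t<\alpha+\beta$, equality holds if and only if $K$ is
a parallelotope.
\end{theorem}

There is a functional form as well.

\begin{theorem}[Reverse Young inequality]\label{thm:young}
Every even, integrable, log-concave function $f$ on $\R^n$ satisfies
\[
\int_{\R^n}\int_{\R^n}f(x)f(y)f(x+y)\,dx\,dy
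\geq\left(\frac34\right)^n\left(\int_{\R^n}f^{3/2}\right)^2,
\]
and equality holds for the indicator function of $[-1,1]^n$.
\end{theorem}

The sharp Young inequality~\cite{Beckner,BL} bounds the same double integral
from above, with $\sqrt3/2$ in place of $3/4$. In terms of R\'enyi entropies,
Theorem~\ref{thm:young} says that independent copies $X,Y,Z$ of a symmetric
log-concave vector satisfy
\[
h_\infty(X+Y+Z)\leq h_{3/2}(X)+n\log\frac43 .
\]
Reverse entropy power inequalities for log-concave vectors, with unspecified
constants, go back to Bobkov and Madiman~\cite{BM}.

Here is the idea of the proofs. In dimension one the event in question is a
hexagon. In a suitable direction this hexagon has the same chord lengths as
a parallelogram. The $n$-dimensional analogue of the parallelogram is a
linear image of $K\times K$, so its volume is known. Each section of the
$n$-dimensional analogue of the hexagon contains a Minkowski combination of a
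section of that body with its reflection, and the Brunn--Minkowski inequality
compares the two volumes. Comparing volumes section by section in this way is
the classical mechanism of Steiner symmetrization and of the proof in~\cite{BLL}.
What we add is the choice of the parallelogram.

Section~\ref{sec:preliminaries} collects the tools, including a
characterization of parallelotopes that settles the equality cases.
The three theorems are proved in Section~\ref{sec:proofs}.

We stress that these results fall short of the strong slicing conjecture.
We do not determine the minimum of $p_k$ for any $k\geq4$, and we obtain no new
bound on $L_K$.

\section{Preliminaries}
\label{sec:preliminaries}

\paragraph{Brunn--Minkowski and Pr\'ekopa--Leindler.}
Our reference for convex geometry is Schneider~\cite{Schneider}.
Let $M$ be a convex body and $0<\lambda<1$. The Brunn--Minkowski inequality,
applied to $M$ and $-M$, gives
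\begin{equation}\label{eq:BM}
|\lambda M-(1-\lambda)M|\geq|M|.
\end{equation}
Equality holds if and only if $-M$ is a translate of $M$, that is, $M$ has a
center of symmetry. Similarly, the Pr\'ekopa--Leindler inequality shows that
nonnegative measurable functions $F,g$ on $\R^n$ obey
\begin{equation}\label{eq:PL}
F\left(\frac{m-m'}2\right)\geq\sqrt{g(m)g(m')}\ \text{ for all }m,m'
\quad\Longrightarrow\quad\int F\geq\int g .
\end{equation}

\paragraph{Surface area measures.}
Let $S_K$ denote the surface area measure of a convex body $K$. By
Minkowski's uniqueness theorem, $S_K$ determines $K$ up to translation.
In particular, $S_K$ is even exactly when $K$ has a center of symmetry.
For convex bodies $K$ and $L$ we have the translative formula
\begin{equation}\label{eq:translative}
\int S_{K\cap(z+L)}\,dz=|L|\,S_K+|K|\,S_L,
\end{equation}
where $z$ ranges over the interior of $K-L$. Indeed, by Fubini's theorem the
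set $\partial K\cap\partial(z+L)$ has zero $(n-1)$-dimensional measure for
almost every $z$. For such $z$ the boundary of $K\cap(z+L)$ splits, up to a null
set, into $\partial K\cap(z+L)$ and $K\cap\partial(z+L)$. Integrating the two
parts gives the two terms in~\eqref{eq:translative}.

\paragraph{Intersections of homothets.}
Characterizations of convex bodies by their intersections with homothetic
copies go back to Rogers and Shephard~\cite{RS}. We need the following one.

\begin{lemma}\label{lem:box}
Let $K\subset\R^n$ be a convex body and let $R>1$. Suppose that
$K\cap(z-RK)$ has a center of symmetry for almost every $z$ in the interior
of $(1+R)K$. Then $K$ is a parallelotope.
\end{lemma}

\begin{proof}
We may assume that $n\geq2$. On the interior of $(1+R)K$ the intersection
depends continuously on $z$ in the Hausdorff metric, so the hypothesis holds
for every such $z$.

\emph{Step 1: $K$ is symmetric.} By~\eqref{eq:translative} with $L=-RK$, the
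measure $R^{n-1}|K|\,(R\,S_K+S_{-K})$ is even. Hence
$(R-1)(S_K-S_{-K})=0$, and $K$ has a center of symmetry. The hypothesis is
invariant under translations of $K$, so from now on $K=-K$. Write
$\|\cdot\|=\|\cdot\|_K$.

Call $p\in\partial K$ regular if there is only one $\theta$ in the polar body
$K^\circ$ with $\langle\theta,p\rangle=1$, and call this $\theta$ its normal.
For such a point and $0<\varepsilon<2$, the body
\[
M_\varepsilon=K\cap\bigl((R-1+\varepsilon)p+RK\bigr)
\]
has a center of symmetry. It contains $p$, because $|2-R-\varepsilon|\leq R$.
It does not contain $-p$, because $R+\varepsilon>R$. Therefore its center is
not the origin.

\emph{Step 2: if $\theta$ is the normal of a regular point $p$, then
$|\langle\theta,x\rangle|=1$ for every extreme point $x$ of $K$.}
First note that
\begin{equation}\label{eq:strict}
x\in K,\quad\langle\theta,x\rangle>-1
\quad\Longrightarrow\quad\|x-(R-1)p\|<R .
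\end{equation}
Otherwise some $\eta\in K^\circ$ would satisfy
$\langle\eta,x\rangle=\langle\eta,-p\rangle=1$. Regularity forces
$\eta=-\theta$, and then $\langle\theta,x\rangle=-1$.

Suppose that the claim fails. Exposed points are dense among extreme points
(Straszewicz's theorem), so there is an exposed point $x_0$ with
$|\langle\theta,x_0\rangle|<1$. Choose $\delta>0$ with
$|\langle\theta,x_0\rangle|<1-\delta$ and set
$K'=\{x\in K:|\langle\theta,x\rangle|\leq1-\delta\}$.
For all $u$ in an open neighborhood $W$ of a vector exposing $x_0$, the maximum
of $\langle u,\cdot\rangle$ over $K$ is attained in $K'$. Since $K'=-K'$, the
same is true for $-u$. By~\eqref{eq:strict} and compactness,
$K'\subset M_\varepsilon\subset K$ for small $\varepsilon$. The support
function of $M_\varepsilon$ then takes equal values at $u$ and $-u$ for all
$u\in W$. Thus the center of $M_\varepsilon$ is orthogonal to $W$ and must be the
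origin, a contradiction.

\emph{Step 3: $K$ is a polytope.} The norm is differentiable almost everywhere,
and its gradients are normals of regular points. These normals span $\R^n$,
since otherwise the norm would be constant along some direction. Applying
Step~2 to $n$ linearly independent normals leaves at most $2^n$ extreme points.

\emph{Step 4: $K$ is a prism over each facet.} Let $F$ be a facet and let $p$
lie in its relative interior. Then $p$ is regular; let $\theta$ be its normal.
By Step~2, $K=\conv(F\cup-F)$. The normal $\eta$ of any facet other than $\pm F$
satisfies $|\langle\eta,p\rangle|<1$. So for small $\varepsilon$,
\[
M_\varepsilon=\{x\in K:\langle\theta,x\rangle\geq-1+\varepsilon\}.
\]
The faces of this body in the directions $\theta$ and $-\theta$ are $F$ and
$\frac\varepsilon2F-(1-\frac\varepsilon2)F$. They have the same
$(n-1)$-dimensional volume, since $M_\varepsilon$ has a center of symmetry. By
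the equality case of~\eqref{eq:BM} in dimension $n-1$, we have $-F=F-2e$ for some
vector $e$ with $\langle\theta,e\rangle=1$. Consequently $K=F+[-2e,0]$, and
all facet normals other than $\pm\theta$ are orthogonal to $e$.

Let $\pm\theta_1,\ldots,\pm\theta_m$ be the facet normals of $K$. We have found
vectors $e_1,\ldots,e_m$ with $\langle\theta_i,e_j\rangle=\delta_{ij}$. The
$\theta_i$ are therefore linearly independent, so $m=n$ and $K$ is a
parallelotope.
\end{proof}

\section{Proofs of the inequalities}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:distance}]
Set $\lambda=t/2$. In the variables $x=d+z$, $y=d-z$, whose Jacobian is $2^n$,
\begin{equation}\label{eq:sections}
|K|^2\,\P\bigl(X-Y\in t(K-K)\bigr)=2^n\int_{\R^n}|N_d|\,dd,
\end{equation}
where
\[
N_d=\{z\in\lambda(K-K):d+z\in K,\ d-z\in K\}.
\]
Consider the compact convex sets
\[
M_d=\{m\in K:d-\lambda m\in(1-\lambda)K\}.
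\]
Fubini's theorem gives $\int|M_d|\,dd=(1-\lambda)^n|K|^2$.
If $m,m'\in M_d$ and $z=\lambda(m-m')$, then
\[
d+z=\lambda m+(d-\lambda m')\in K,\qquad
d-z=\lambda m'+(d-\lambda m)\in K .
\]
Hence $N_d\supset\lambda(M_d-M_d)$, and~\eqref{eq:BM} yields
$|N_d|\geq(2\lambda)^n|M_d|$. Inserting this in~\eqref{eq:sections} we find
\[
\P\bigl(X-Y\in t(K-K)\bigr)\geq\bigl(4\lambda(1-\lambda)\bigr)^n
=\bigl(t(2-t)\bigr)^n .
\]

For $K=[0,1]^n$ the coordinates are independent and each contributes
$1-(1-t)^2=t(2-t)$. By affine invariance, parallelotopes give equality.
Conversely, equality forces equality in~\eqref{eq:BM} for almost every $d$ with
$|M_d|>0$. Now $M_d=K\cap(d/\lambda-RK)$ with $R=(1-\lambda)/\lambda>1$, so
Lemma~\ref{lem:box} shows that $K$ is a parallelotope.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
If $t\geq\alpha+\beta$, both sides equal one. If $t\leq|\alpha-\beta|$, say
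$\alpha\geq\beta+t$, then $(tK-\beta y)/\alpha\subset K$ for every $y\in K$, and
both sides equal $(t/\alpha)^n$. In the remaining case the numbers
\[
a=\alpha+t-\beta,\qquad b=\beta+t-\alpha,\qquad c=\alpha+\beta-t
\]
are positive, and $a+b=2t$, $a+c=2\alpha$, $b+c=2\beta$. The set
$\{|x+y|\leq t\}$ is obtained from $[-\alpha,\alpha]\times[-\beta,\beta]$ by
removing two right isosceles triangles with legs $c$. Therefore
\begin{equation}\label{eq:one-dim}
\P\bigl(|\alpha U+\beta V|\leq t\bigr)=\frac{(a+c)(b+c)-c^2}{4\alpha\beta}
=\frac{ab+bc+ca}{4\alpha\beta}.
\end{equation}

In dimension $n$ we need the volume of
\[
H=\{(x,y):x\in\alpha K,\ y\in\beta K,\ x+y\in tK\},
\]
which equals $(\alpha\beta)^n|K|^2\,\P(\|\alpha X+\beta Y\|_K\leq t)$.
Substitute $x=(as+d)/2$ and $y=(bs-d)/2$. Then $x+y=ts$, the Jacobian is
$((a+b)/4)^n$, and
\[
|H|=\left(\frac{a+b}4\right)^n\int_{\R^n}|N_d|\,dd,
\]
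where now
\[
N_d=\{s\in K:as+d\in(a+c)K,\ bs-d\in(b+c)K\}.
\]
Define
\[
\lambda=\frac a{a+b},\qquad h=\frac{ab}{a+b},\qquad
M_d=\{m\in K:d-hm\in(h+c)K\},
\]
so that $a(1-\lambda)=b\lambda=h$ and $\int|M_d|\,dd=(h+c)^n|K|^2$.

Let $m,m'\in M_d$ and $s=\lambda m-(1-\lambda)m'$. Using $K=-K$ and
$h<\min\{a,b\}$, we get $s\in K$ and
\[
\begin{split}
as+d&=(a-h)m+(d-hm')\in(a-h)K+(h+c)K=(a+c)K,\\
bs-d&=-(b-h)m'-(d-hm)\in(b-h)K+(h+c)K=(b+c)K.
\end{split}
\]
Thus $N_d\supset\lambda M_d-(1-\lambda)M_d$, and $|N_d|\geq|M_d|$
by~\eqref{eq:BM}. It follows that
\[
|H|\geq\left(\frac{(a+b)(h+c)}4\right)^n|K|^2
=\left(\frac{ab+bc+ca}4\right)^n|K|^2 .
\]
In view of~\eqref{eq:one-dim}, this is the asserted inequality.

Parallelotopes give equality, by independence of the coordinates in the cube.
If equality holds, then $M_d=K\cap(d/h-RK)$, with $R=1+c/h>1$, has a center of
symmetry for almost every $d$ with $|M_d|>0$. Lemma~\ref{lem:box} completes the
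proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:young}]
For $d\in\R^n$ let
\[
F_d(s)=f(s)\,f\Bigl(\frac{d+s}2\Bigr)f\Bigl(\frac{d-s}2\Bigr),
\qquad
g_d(m)=f(m)^{3/2}f\Bigl(\frac{2d-m}3\Bigr)^{3/2}.
\]
Given $m,m'\in\R^n$, put $s=(m-m')/2$, $w=(2d-m)/3$ and $w'=(2d-m')/3$. Then
\[
\frac{d+s}2=\frac14m+\frac34w',\qquad\frac{d-s}2=\frac14m'+\frac34w .
\]
Since $f$ is even and log-concave,
\[
F_d(s)\geq\sqrt{f(m)f(m')}\cdot f(m)^{1/4}f(w')^{3/4}\cdot f(m')^{1/4}f(w)^{3/4}
=\sqrt{g_d(m)g_d(m')} .
\]
By~\eqref{eq:PL}, $\int F_d\geq\int g_d$. With $x=(s+d)/2$ and $y=(s-d)/2$ we
conclude that
\[
\begin{split}
\iint f(x)f(y)f(x+y)\,dx\,dy
&=2^{-n}\iint F_d(s)\,ds\,dd\\
&\geq2^{-n}\iint g_d(m)\,dm\,dd
=2^{-n}\left(\frac32\right)^n\left(\int f^{3/2}\right)^2 .
\end{split}
\]
For the indicator function of $[-1,1]^n$ both sides equal $3^n$.
\end{proof}

\begin{remark}
The next case, $k=4$, concerns the additive energy of a symmetric body.
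If $q$ is the density of $X+Y$, then $p_4(K)=|K|\int q^2$. The Cauchy--Schwarz
inequality and Theorem~\ref{thm:weights} give, for $0<t<2$,
\[
p_4(K)\geq t^{-n}\,\P(X+Y\in tK)^2\geq\left(\frac{t(4-t)^2}{16}\right)^n .
\]
The best choice is $t=4/3$, which yields $p_4(K)\geq(16/27)^n$. The cube has
$p_4=(2/3)^n$, and we do not know whether it is the minimizer.
\end{remark}

\end{document}
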